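\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Holomorphic Morse inequalities for orbifolds\\ with optimal remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the error term $o(p^n)$ in the strong and weak holomorphic Morse inequalities can be replaced by $O(p^{n-1})$, for every smooth Hermitian line bundle on a compact complex orbifold of dimension $n$. Nothing is assumed about the curvature. The order $p^{n-1}$ is optimal in every degree, and to our knowledge the result is new even for manifolds. As an application, we obtain the corank one case of a conjecture of Ma, Marinescu and Zelditch.
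\end{abstract}

\section{Introduction}

The classical Morse inequalities bound alternating sums of Betti numbers by the corresponding counts of critical points of a Morse function. Following Witten's analytic approach to them \cite{Wi}, Demailly \cite{De85} found a holomorphic counterpart, in which critical points are replaced by curvature. Let $(L,h^L)$ be a Hermitian holomorphic line bundle and $E$ a holomorphic vector bundle on a compact complex manifold $M$ of dimension $n$. Let $\Theta=\frac{\sqrt{-1}}{2\pi}R^L$ be the Chern form of $L$. Write $M(q)$ for the set where $\Theta$ is non-degenerate of index $q$, and $M(\le q)=\bigcup_{j\le q}M(j)$. Demailly's inequalities read
\begin{equation}\label{old}
\sum_{j=0}^q(-1)^{q-j}\dim H^j(M,L^p\otimes E)\le \rk(E)\frac{p^n}{n!}\,I_q(h^L)+o(p^n),
\qquad I_q(h^L):=\int_{M(\le q)}(-1)^q\Theta^n .
\end{equation}
Bismut \cite{Bi} derived them from the heat equation (see also \cite{MM}). Puchol \cite[Theorem 1 and Section 4]{Pu} extended that proof to compact complex orbifolds, for all $0\le q\le n$. There are also versions for singular metrics \cite{Bon}, for coherent sheaves \cite{Wu} and for sequences of line bundles \cite{LMMW}. These results determine the leading term and give no rate for the remainder.

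Better estimates are known under assumptions on the curvature, when $M$ is a manifold. If $\Theta\ge0$, Berndtsson \cite{Be} proved that $\dim H^q=O(p^{n-q})$; see \cite{WZ} for $E$ of higher rank. If $\Theta$ has rank at most $n-s$ everywhere, Ma, Marinescu and Zelditch \cite{MMZ} conjectured a bound equivalent to $\dim H^q=O(p^{n-s})$ for all $q$. Bouche \cite{Bou} had proved this when $\ker\Theta$ contains the tangent bundle of a foliation of complex dimension $s$. Recently Qin \cite{Qi} obtained $O(p^{n-s+\e})$ for every $\e>0$ in general, and removed the $\e$ for $q\in\{0,n\}$ and for nef bundles on Fujiki manifolds.

This leaves the question of the true size of the remainder in \eqref{old} when the curvature degenerates and changes signature along an arbitrary closed set. We answer it here.

From now on $M$ is a compact complex orbifold of dimension $n$, and $(L,h^L)$, $(E,h^E)$ are proper holomorphic orbifold bundles with smooth Hermitian metrics, $L$ being of rank one. This is the setting of \cite{Pu}.

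\begin{theorem}\label{main}
There is $C>0$ such that for all $p\ge1$ and $0\le q\le n$,
\begin{equation}\label{new}
\sum_{j=0}^q(-1)^{q-j}\dim H^j(M,L^p\otimes E)\le \rk(E)\frac{p^n}{n!}\int_{M(\le q)}(-1)^q\Theta^n+Cp^{n-1},
\end{equation}
and for $q=n$ the two sides differ by $O(p^{n-1})$. In particular,
\begin{equation}\label{weak}
\dim H^q(M,L^p\otimes E)\le \rk(E)\frac{p^n}{n!}\int_{M(q)}(-1)^q\Theta^n+2Cp^{n-1}.
\end{equation}
\end{theorem}

\begin{remark}
The order $p^{n-1}$ cannot be lowered, for any $n$ and $q$. Take the product of $q$ curves of genus two, each with a negatively curved bundle of degree $-1$, and of $n-q$ copies of $(\mathbb P^1,\mathcal O(1))$. With $E$ trivial, the left side of \eqref{new} is $(p+1)^n$ and the main term is $p^n$. Our constant $C$ depends on $h^L$, and the proof does not make it effective.
\end{remark}

The heat kernel at time $u/p$ yields $I_q(h^L)$ only in the limit $u\to\infty$, and its asymptotics are not uniform in $u$ where $\Theta$ degenerates. We get around this in three steps.

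The first is a dichotomy. If some smooth metric on $L$ has a smaller integral $I_q$ than $h^L$, then \eqref{old} for that metric already implies \eqref{new}. So we may suppose that $h^L$ attains the infimum of $I_q$. Such infima were studied by Demailly \cite{De10}. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\Theta$ for a Hermitian metric on $M$; their signs do not depend on this metric. For a minimizer, $\lambda_{q+1}$ cannot change sign along a null direction, in the following sense.

\begin{theorem}\label{minimizer}
Let $q<n$ and suppose that $h^L$ minimizes $I_q$ among smooth metrics. There is a measurable function $\rho\colon M\to[0,1]$, equal to $1$ on $\{\lambda_{q+1}>0\}$ and to $0$ on $\{\lambda_{q+1}<0\}$, such that the closed set
\[
\Sigma=\supp\rho\cap\supp(1-\rho)\subset\{\lambda_{q+1}=0\}
\]
has the following property. On an open subset of a chart where $\Theta$ has rank at least $n-1$, the flow of any smooth real vector field which lies in $\ker\Theta$ along $\Sigma$ preserves $\Sigma$.
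\end{theorem}

Supports are essential supports. Thus on a connected open set disjoint from $\Sigma$, either $\rho=0$ almost everywhere or $\rho=1$ almost everywhere.

The second step is to let the metric of $M$ depend on $p$. A \emph{scale} $(G,Q)$ consists, roughly, of metrics $G$ of uniformly bounded geometry and of functions $Q$ which bound the size of $p\Theta$ for $G$ (Definition \ref{scale}). We write $\sigma_1\le\dots\le\sigma_n$ for the absolute values of the eigenvalues of $p\Theta/Q$ with respect to $G$.

\begin{theorem}\label{adapted}
In the situation of Theorem \ref{minimizer}, with $n\ge3$, there are a scale $(G,Q)$ and a constant $c_*>0$ such that:
\begin{enumerate}
\item[(a)] $\sigma_2+Q^{-1}$ is bounded below by a positive constant;
\item[(b)] a cell of the scale does not meet $\Sigma$ if $Q\ge1/c_*$ at its centre;
\item[(c)] $\displaystyle\int_MQ^{n-2}\,dv_G+\int_{\{\sigma_1<c_*\}}Q^{n-1}\,dv_G=O(p^{n-1})$.
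\end{enumerate}
\end{theorem}

The construction uses slowly varying metrics in the sense of H\"ormander \cite{Ho79}, in the spirit of the decompositions of Fefferman and Phong \cite{FP}, and the rescaling of vector fields of Nagel, Stein and Wainger \cite{NSW}.

In the third step we compute traces for this metric. No large time limit is needed. Let $D=\sqrt2(\db+\db^*)$ act on $\Omega^{0,\bullet}(M,L^p\otimes E)$, with the adjoint taken for $G$, and let $\Tr_j$ be the trace in degree $j$.

\begin{theorem}\label{traces}
For the scale of Theorem \ref{adapted}, there is $\eta>0$ such that every even Schwartz function $f\ge0$ with $f(0)=1$ and $\supp\hat f\subset[-\eta,\eta]$ satisfies
\[
\sum_{j=0}^q(-1)^{q-j}\Tr_j[f(D)]=\rk(E)\frac{p^n}{n!}\,I_q(h^L)+O(p^{n-1}).
\]
\end{theorem}

Here we borrow two further ideas. One is integration by parts in selected directions, from the $\db$-Neumann problem \cite{Ho65,HR}. The other is the principle of Cheeger and Gromov \cite{CG} that, in bounded geometry, cutting an index problem costs no more than the volume of the cut.

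Theorem \ref{main} has the following application.

\begin{theorem}\label{appl}
\begin{enumerate}
\item[(i)] If $M(q)=\emptyset$, then $\dim H^q(M,L^p\otimes E)=O(p^{n-1})$. In particular this holds for all $q$ if $\Theta$ is everywhere degenerate.
\item[(ii)] For every $q$,
\[
\dim H^q(M,L^p\otimes E)\ge\rk(E)\frac{p^n}{n!}\int_{M(q-1)\cup M(q)\cup M(q+1)}(-1)^q\Theta^n-O(p^{n-1}).
\]
\end{enumerate}
\end{theorem}

Part (i) proves the conjecture of \cite{MMZ} for $s=1$, on orbifolds as well, and so removes the $\e$ from Qin's bound in that case. We do not treat $s\ge2$.

Section \ref{S2} introduces scales and collects the facts we quote. Theorems \ref{minimizer}, \ref{adapted} and \ref{traces} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. Theorem \ref{main} is deduced in Section \ref{S6}, and Theorem \ref{appl} in Section \ref{S7}.

\section{Background on orbifolds and scales}\label{S2}

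\subsection{Definitions}

Our conventions on orbifolds are those of \cite[Section 2]{Pu}; in particular the local groups act effectively. We fix a Hermitian metric $\omega$ and a finite family of charts $(\Gamma,\widetilde U)$, $\widetilde U\subset\C^n$, covering $M$, each relatively compact in a larger chart. Local constructions are made in these charts, on sets of small diameter, and need not be $\Gamma$-invariant. Objects and their lifts have the same name.

The notations $a\lesssim b$ and $a=O(b)$ involve constants independent of $p$ and of the point considered, and $a\approx b$ means $a\lesssim b\lesssim a$. A family of smooth maps or tensors on a ball is called \emph{bounded} if it is bounded in $\mathcal C^k$ for each $k$. Real $(1,1)$-forms are identified with Hermitian forms, $J$ is the complex structure, and $\B$ is the unit ball of $\R^{2n}=\C^n$.

\begin{definition}\label{scale}
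A \emph{scale} consists, for each $p$, of a smooth Hermitian metric $H$ on $M$, a smooth function $P\gtrsim1$, and for each $x\in M$ a smooth embedding $\kappa_x$ of $\B$ in a chart, with $\kappa_x(0)$ a lift of $x$. Setting $\theta=p\Theta/P$, we require that
\[
\kappa_x,\quad \kappa_x^*J,\quad \kappa_x^*H,\quad (\kappa_x^*H)^{-1},\quad \kappa_x^*\theta,\quad \kappa_x^*\,d\log P,\quad \kappa_x^*\,d\log(dv_H/dv_\omega)
\]
be bounded. We call $\kappa_x$, or its image, the \emph{cell} centred at $x$. The scale is \emph{affine} if the $\kappa_x$ are complex affine. Its \emph{cost} is $\int_MP^{n-1}dv_H$.
\end{definition}

Given a scale, $\lambda_1\le\dots\le\lambda_n$ denote the eigenvalues of $\theta$ for $H$, and $\sigma_1\le\dots\le\sigma_n$ those of its absolute value $|\theta|$. Boundedness of a tensor refers to the cells. Cells may be shrunk by a fixed factor at will. For each small fixed $\eta$, there is a cover of $M$ by $H$-balls $B(x_i,\eta)$ with bounded overlap and a bounded subordinate partition of unity. The basic example is $(H,P)=(\omega,p)$, an affine scale of cost $O(p^{n-1})$.

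\begin{lemma}\label{smoothing}
Let $H^0$ be a Hermitian metric and $P^0\gtrsim1$ a function, depending on $p$ and not necessarily continuous. Suppose that embeddings $\kappa_x$ are given such that:
\begin{enumerate}
\item[(i)] $\kappa_x^*H^0$ is uniformly equivalent to the Euclidean metric, and $P^0\circ\kappa_x\approx P^0(x)$;
\item[(ii)] $\kappa_x$, $\kappa_x^*J$, $d\log|\det d\kappa_x|$ and $\kappa_x^*(p\Theta)/P^0(x)$ are bounded;
\item[(iii)] the transition maps between cells, including those given by the local groups, are bounded.
\end{enumerate}
Then there is a scale $(H,P)$ with these cells and with $H\approx H^0$, $P\approx P^0$. If the $\kappa_x$ are holomorphic, (iii) follows from (i) after the cells are shrunk.
\end{lemma}

\begin{proof}
By (i), the transition maps have first derivatives $O(1)$. For holomorphic cells, the Cauchy estimates then give (iii) on the half-size cells. It also follows that, for small $\eta$, if $\kappa_y(\eta\B)$ meets $\kappa_x(\eta\B)$ then it lies in $\kappa_x(C\eta\B)$.

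Choose a maximal family of points $x_i$ for which the sets $\kappa_{x_i}(\eta\B)$ have disjoint images in $M$. The sets $\kappa_{x_i}(C\eta\B)$ cover $M$. Comparing volumes, we see that the sets $\kappa_{x_i}(2C\eta\B)$ and their translates under the local groups have bounded overlap. Let $\zeta_i$ be the image under $\kappa_{x_i}$ of a fixed cutoff function supported in $2C\eta\B$ and equal to $1$ on $C\eta\B$. Let $g_i$ be the image of the Euclidean metric. Put $H=\sum\zeta_i(g_i+J^*g_i)$ and $P=\sum\zeta_iP^0(x_i)$, summing also over translates. These satisfy Definition \ref{scale} by (ii) and (iii).
\end{proof}

The next lemma is a simple case of \cite{NSW}.

\begin{lemma}\label{frames}
Let $W_1,\dots,W_{2n}$ be a local frame with $[W_i,W_j]=\sum_k c_{ij}^kW_k$. Suppose that
\[
\kappa(v)=e^{v_1W_1}\circ\dots\circ e^{v_{2n}W_{2n}}(x)
\]
embeds a cube of fixed size, on whose image the $c_{ij}^k$ and each of their iterated derivatives along the frame are $O(1)$. Then on a smaller fixed cube, the matrix of the frame in the coordinates $v$ and its inverse are bounded.
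\end{lemma}

\begin{proof}
Write $\partial_{v_j}=\sum_k\alpha_j^kW_k$. On $\{v_1=\dots=v_{i-1}=0\}$ we have $\partial_{v_i}=W_i$, and hence $\partial_{v_i}\alpha_j^k=-\sum_lc_{il}^k\alpha_j^l$ for $j>i$. So $\alpha_j$ is obtained by solving linear differential equations successively in $v_{j-1},\dots,v_1$. This shows that $\alpha=\mathrm{Id}+O(|v|)$, and that a $\mathcal C^m$ bound on the $c_{ij}^k\circ\kappa$ gives one on $\alpha$. Conversely, a $\mathcal C^m$ bound on $\alpha$ gives a $\mathcal C^{m+1}$ bound on the $c_{ij}^k\circ\kappa$ by the chain rule. We conclude by induction on $m$.
\end{proof}

\subsection{Dirac operators and kernels}

Let $(G,Q)$ be a scale. Let $\nabla$ be the Clifford connection on $\Lambda^{0,\bullet}\otimes L^p\otimes E$ given by the Levi-Civita connection of $G$ and the Chern connections of $\det TM$, $L$ and $E$. Let $D^c$ be the associated spin$^c$ Dirac operator. We quote three facts.

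First, $D-D^c$ is an odd self-adjoint endomorphism given by the torsion of $G$, so it is bounded. The Lichnerowicz formula takes the form
\begin{equation}\label{lich}
(D^c)^2=\nabla^*\nabla+2\pi Q\,\mathcal R+O(1),\qquad
\mathcal R\,\bar w^I=\Big(\sum_{i\in I}\lambda_i-\sum_{i\notin I}\lambda_i\Big)\bar w^I ,
\end{equation}
where $(w_i)$ is a unitary basis diagonalizing $\theta$ at the point considered \cite[Sections 1.3 and 1.4]{MM}.

Second, let $k$ be a Schwartz function with $\supp\hat k\subset[-\eta,\eta]$, $\eta$ small. By finite propagation speed (see \cite[Sections 2.2 and 3.1]{Pu}), the kernel of $k(D)$ on the diagonal is
\begin{equation}\label{kernel}
k(D)(x,x)=\sum_{\gamma\in\Gamma}\gamma\,\widetilde{k(D)}(\gamma^{-1}x,x).
\end{equation}
The kernel $\widetilde{k(D)}(y,x)$ in the chart vanishes for $\dist(x,y)>\eta$, and depends only on the operator within distance $\eta$ of $x$. The same holds for $D^c$ and its bounded perturbations of order zero. Where $Q=O(1)$, these operators have bounded coefficients in a radial gauge, so \eqref{kernel} is $O(1)$ there by elliptic estimates.

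Third, the local equivariant index theorem (\cite[Theorems 4.1 and 6.11]{BGV}; see \cite{Du} for orbifolds) gives, for fixed $p$ and any smooth function $\chi$,
\begin{equation}\label{lit}
\lim_{u\to0}\Str\big[\chi e^{-u(D^c)^2}\big]=\int_M\chi\,\widehat A(G)\,e^{c_1(\det TM,G)/2}\,\mathrm{ch}(E,h^E)\,e^{p\Theta}+\sum_Z\int_Z\chi\,\Xi_Z\,e^{p\Theta}.
\end{equation}
The finitely many strata $Z$ are locally fixed point sets of elements $\gamma\ne1$. They are totally geodesic and of complex dimension at most $n-1$. Up to a locally constant factor of modulus one, $\Xi_Z$ is a polynomial in the curvatures of $TM$, $\det TM$ and $E$, with coefficients determined by the action of the local group.

\section{Minimizing metrics}\label{S3}

We use a theorem of Bony \cite[Th\'eor\`eme 2.1]{Bo}. Let $F$ be a closed subset of an open set of $\R^m$, and $X$ a Lipschitz vector field. Suppose that $X(y)$ is tangent to the boundary of every closed ball which meets $F$ only at a point $y$ of its boundary. Then the flow of $X$ preserves $F$.

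\begin{proof}[Proof of Theorem \ref{minimizer}]
We use the metric $\omega$ and write $\lambda=\lambda_{q+1}$. Up to a positive constant, the integrand of $I_q$ is $(-1)^q\lambda_+\prod_{j\ne q+1}\lambda_j$, a locally Lipschitz function of $\Theta$. For a smooth real function $\psi$, define $g_\psi$ by
\[
g_\psi\,dv_\omega=(-1)^q\,\Theta^{n-1}\wedge\sqrt{-1}\,\partial\db\psi .
\]
Differentiating $I_q(h^Le^{-t\psi})$ at $t=0^+$ by dominated convergence, we get
\[
\Lambda(g_\psi)\ge0,\qquad\text{where}\quad \Lambda(g)=\int_{\{\lambda>0\}}g\,dv_\omega+\int_{\{\lambda=0\}}g_+\,dv_\omega .
\]
Indeed, near a form for which $\lambda=0$ is a simple eigenvalue, the integrand is the positive part of $(-1)^q\det\Theta$. At a form of corank at least two, its derivative and $g_\psi$ both vanish.

The functional $\Lambda$ is sublinear and continuous on $L^1(M)$. By the Hahn--Banach theorem, some linear functional bounded above by $\Lambda$ vanishes on all the $g_\psi$. It is integration against a function $\rho$ with $0\le\rho\le1$, $\rho=1$ on $\{\lambda>0\}$ and $\rho=0$ on $\{\lambda<0\}$. By averaging over $\Gamma$, the equation $\int\rho\, g_\psi\,dv_\omega=0$ holds for all compactly supported $\mathcal C^2$ functions $\psi$ in a chart.

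We now work near a point of $\Sigma$ where $\Theta$ has rank $n-1$. There $\lambda$ and its eigenline $N$ are smooth. Since $\Theta$ is closed, $g_\psi=\dv(\mathcal A\grad\psi)$, where $\mathcal A$ acts on the $j$-th eigenline by $(-1)^q\prod_{k\ne j}\lambda_k$, up to a positive constant. So $\mathcal A=\mathcal A_0+\lambda\mathcal A_1$, where $\mathcal A_1$ is smooth and $\mathcal A_0$ is a smooth positive multiple of the projection onto $N$. As $d\lambda=0$ almost everywhere on $\{\lambda=0\}$, we have $\rho\,\dv(\lambda Y)=\dv(\lambda_+Y)$ almost everywhere, for any $\mathcal C^1$ vector field $Y$. Therefore
\begin{equation}\label{EL}
\int\rho\,\dv(\mathcal A_0\grad\psi)\,dv_\omega=0 .
\end{equation}

Suppose that a ball $\{v\ge0\}$, with $v=R^2-|z-z_0|^2$, meets $F=\supp\rho$ only at a boundary point $y$, and that $dv(y)$ does not vanish on $N$. Take $\psi=\zeta\,(v+\delta)_+^3$, where $\zeta$ is a cutoff function equal to $1$ near $y$. As $\delta\to0$, the set $F\cap\supp\psi$ shrinks to $y$. On this set $0\le v+\delta\le\delta$, and for small $\delta$
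\[
\dv(\mathcal A_0\grad\psi)=6(v+\delta)\langle\mathcal A_0\grad v,\grad v\rangle+3(v+\delta)^2\dv(\mathcal A_0\grad v)\ge c\,(v+\delta)
\]
with $c>0$. This contradicts \eqref{EL}, because $y\in\supp\rho$.

By Bony's theorem, the flows of sections of $N$ preserve $\supp\rho$. Since \eqref{EL} also holds for $1-\rho$, they preserve $\Sigma$. Finally, a vector field as in the statement agrees on $\Sigma$ with its projection onto $N$, so the two have the same trajectories through points of $\Sigma$.
\end{proof}

\section{Rescaling}\label{S4}

In this section $n\ge3$, and $\nabla$ is the Chern connection of the metric of the scale being considered. We refine the scale $(\omega,p)$ four times. Only the last refinement uses Theorem \ref{minimizer}.

\subsection{Affine refinements}

Let $(H,P)$ be an affine scale. Let $s,t$ be positive functions on $M$, put $A=|\theta|+sH$, and assume
\begin{equation}\label{adm}
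s\lesssim1,\qquad P^{-1}\lesssim t\lesssim s^2,\qquad t\,|\nabla\theta|_A^2\lesssim1 .
\end{equation}
The norm $|\cdot|_A$ is taken in all three slots of $\nabla\theta$. In the coordinates of the cell centred at $x$, let $\mathcal E_c(x)=\{v:|v|^2_{A(x)}<c^2t(x)\}$. This ellipsoid has $H$-diameter $O(c\sqrt{t(x)/s(x)})$.

\begin{lemma}\label{refine}
For small $c$ and $y\in\mathcal E_c(x)$,
\begin{equation}\label{stab}
|\sigma_j(y)-\sigma_j(x)|\lesssim c\,\big(\sigma_j(x)+s(x)\big).
\end{equation}
Suppose also that $s$ and $t$ are \emph{slowly varying}: for some fixed $c$ and all $x$, we have $s\approx s(x)$ and $t\approx t(x)$ on $\mathcal E_c(x)$. Then there is an affine scale $(H',P')$ with $H'\approx A/t$ and $P'\approx Pt$. It satisfies
\begin{equation}\label{cost}
\sigma'_j\approx\frac{\sigma_j}{\sigma_j+s},\qquad P'^{\,n-1}dv_{H'}\approx\frac{\prod_j(\sigma_j+s)}{t}\,P^{n-1}dv_H .
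\end{equation}
\end{lemma}

\begin{proof}
Freeze $A,s,t$ at $x$, and let $\nabla^0$ be the flat connection of the cell. We have $s^{1/2}|v|\lesssim|v|_A\lesssim|v|$ and $|\theta_x|_A\lesssim1$. Hence the connection terms in $\nabla\theta-\nabla^0\theta$ have $A$-norm $O(1/s)$ at $x$, and $|\nabla^0\theta(x)|_A\lesssim t^{-1/2}$. For $k\ge2$, we have $|(\nabla^0)^k\theta|_A\lesssim s^{-1-k/2}\lesssim t^{-k/2}$ on the whole cell. So $\theta/t$ is bounded in linear coordinates which are orthonormal for $A/t$, and
\[
|\theta_y-\theta_x|_A\lesssim c\qquad\text{for } y\in\mathcal E_c(x).
\]
Since $A$ and $\theta_x$ are simultaneously diagonal and $H_y=(1+O(c))H_x$, the min-max principle gives \eqref{stab}.

Let $v$ be an $H_y$-unit eigenvector of $\theta_y$ with eigenvalue $\mu$, and let $v'=\mathrm{sgn}(\theta_x)v$. Then
\[
|v|_A^2=\theta_x(v,v')+sH_x(v,v)=\mu H_y(v,v')+O(s)+O(c)|v|_A^2 ,
\]
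so $|v|_A^2\lesssim|\mu|+s$. Applying this to a basis of eigenvectors gives $A\lesssim|\theta_y|+sH_y$. The two forms have comparable determinants by \eqref{stab}, so they are comparable. If $s$ and $t$ are slowly varying, Lemma \ref{smoothing} now applies to $(A/t,Pt)$ with the ellipsoids as cells. The relations \eqref{cost} follow by diagonalizing $\theta$.
\end{proof}

\subsection{Reduction to corank one}

\begin{lemma}\label{corank}
There is an affine scale of cost $O(p^{n-1})$ with $\sigma_2+P^{-1}\gtrsim1$.
\end{lemma}

\begin{proof}
In each step, $(H,P)$ is the scale given by the previous step, and primes refer to the new one. We call $t^{-1}\prod_j(\sigma_j+s)$ the cost factor.

\smallskip
\emph{Step 1: we arrange that $\sigma_3+P^{-1}\gtrsim1$.} Start from $(\omega,p)$ and take $s=\sigma_3+p^{-1/3}$, $t=s^3$. Then \eqref{adm} holds, $s$ is slowly varying by \eqref{stab}, and the cost factor is $O(1)$. Moreover $\sigma_3'+P'^{-1/3}\approx1$.

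\smallskip
Once this holds, consider a point where $\sigma_2+P^{-1}$ is small. On a ball of fixed radius about it, the two eigenvalues of smallest absolute value are separated from the others. They define a bounded complex subbundle $K\subset TM$ of rank two. Put
\[
S=\theta|_K,\qquad T=(\nabla\theta)|_K ,
\]
with all slots restricted to $K$. For the induced connection on $K$, the tensor $T$ is the derivative $\nabla S$ in the directions of $K$.

\smallskip
\emph{Step 2: we arrange in addition that $|T|\gtrsim1$ wherever $\sigma_2+P^{-1}$ is small enough.} Let $\Omega=\{\sigma_2+P^{-1/2}<c_0\}$, with $c_0$ small. Take
\[
s=\sigma_2+|T|^2+P^{-1/2}\ \text{ on }\Omega,\qquad s=1\ \text{ elsewhere},\qquad t=s^2 .
\]
On $\Omega$ we have $|\nabla\theta|_A^2\lesssim|T|^2s^{-3}+s^{-2}$, so \eqref{adm} holds. The ellipsoid $\mathcal E_c(x)$ has diameter $O(c\sqrt s)$, so $|T|$ varies on it by $O(c\sqrt s)$. With \eqref{stab}, this shows that $s$ is slowly varying; note that $s\approx1$ on an ellipsoid not contained in $\Omega$. The cost factor is $O(1)$, and $\sigma_3'+P'^{-1}\gtrsim1$.

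Suppose that $\sigma_2'+P'^{-1/2}\approx(\sigma_2+P^{-1/2})/s$ is small at $x$. Then $x\in\Omega$ and $|T|^2\approx s$. Since $\theta(K,\cdot)=O(\sigma_2)$, the restriction of $p\nabla^0\Theta/P$ to $K$ is $T+O(\sigma_2)$. On $K$ we have $H'\approx H/s$, so the restriction of $p\nabla^0\Theta/P'$ to $K$ has $H'$-norm comparable to $s^{1/2}s^{3/2}s^{-2}=1$. Also $\theta'(K,\cdot)=O(\sigma_2')$ for $H'$, so $K$ makes an angle $O(\sigma_2')$ with $K'$. Hence $|T'|\gtrsim1$ at $x$.

\smallskip
\emph{Step 3: the last affine refinement.} Put $m=\sigma_2+P^{-1/3}$ and $\Omega=\{m<c_0\}$, with a new small $c_0$. On $\Omega$ define
\[
\nu=|S\wedge\nabla S|,\qquad \beta=|\nabla S\wedge\nabla S|,\qquad
\e=\Big(\frac{\nu}{m}\Big)^{1/2}+\beta^{1/3}+m^{1/4}+\frac{P^{-1/3}}{m}\lesssim1 .
\]
The exterior products are taken in the real vector space of Hermitian forms on $K$. Thus $\nu$ and $\beta$ are the norms of $v\mapsto S\wedge\nabla_vS$ and $(v,w)\mapsto\nabla_vS\wedge\nabla_wS$. Take
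\[
s=\e m,\quad t=m^3\quad\text{on }\Omega,\qquad s=t=1\quad\text{elsewhere}.
\]
The first two conditions in \eqref{adm} hold since $P^{-1/3}\le m\le\e^4$. We claim that the third holds, and that $\sigma_1\lesssim s$.

This is clear where $\e\gtrsim1$, so let $\e$ be small. Then $|S|\approx m$, and with $\hat S=S/|S|$ we can write
\[
\nabla S=\xi\otimes\hat S+O(\e^2)
\]
for a real covector $\xi$. By Step 2, $\xi|_K$ has norm $\approx1$. As $\Theta$ is closed, $d\theta=-d\log P\wedge\theta$. Restricted to $K$, this gives $\xi\wedge\hat S=O(\e^2+m)=O(\e^2)$ as a $3$-form. Let $e_1,e_2$ be unit eigenvectors of $\hat S$, with eigenvalues $|b_1|\le|b_2|\approx1$. The coefficients of this $3$-form are $\xi(e_1)b_2$, $\xi(e_2)b_1$ and their conjugates. We get successively $\xi(e_1)=O(\e^2)$, $|\xi(e_2)|\approx1$ and $b_1=O(\e^2)$. So $\sigma_1\lesssim\e^2m\lesssim s$, and every component of $T$ involving $e_1$ or $\bar e_1$ is $O(\e^2)$. Therefore
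\[
|\nabla\theta|_A^2\lesssim m^{-3}+\e^4s^{-3}+s^{-2}\lesssim m^{-3},
\]
which proves the claim.

Next we check slow variation. On an ellipsoid not contained in $\Omega$ we have $s\approx t\approx1$. For $x\in\Omega$, the function $m$ changes on $\mathcal E_c(x)$ by a factor $1+O(c)$, by \eqref{stab}. The diameter of $\mathcal E_c(x)$ is $O(cm\e^{-1/2})=O(c\e^{7/2})$, so $\beta$ changes by $O(c\e^3)$. The derivative of $S\wedge\nabla S$ is $O(\beta+m)=O(\e^3)$ there, so $\nu$ changes by $O(cm\e^2)$. Thus $\e$ changes by $O(c^{1/3}\e)$, as required.

By Lemma \ref{refine} we obtain a scale with $\sigma_2'+P'^{-1/3}\gtrsim1$. The cost factor is $O(\e/m)$ on $\Omega$ and $O(1)$ elsewhere.

\smallskip
\emph{Step 4: the cost.} It suffices to show that $\int\e/m\,dv_H\lesssim1$ over the part of $\Omega$ in any ball of small fixed radius. If this part is not empty, some real component $u$ of $S$ in a bounded unitary frame of $K$ satisfies $|du|\gtrsim1$ and $|u|\lesssim c_0$ at one of its points. For $c_0$ small, the ball therefore lies well inside a box with bounded coordinates $(u,y)$ which contains the slice $u=0$.

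Put $b(y)=S(0,y)$ and $\delta=|b|+\delta_0$, where $\delta_0\approx P^{-1/3}$ is a constant. Then $m\approx|u|+\delta$, and
\[
S=b+u\,\partial_uS+O(u^2),\qquad \nabla S=du\otimes\partial_uS+O(|db|+m).
\]
It follows that $\beta\lesssim|db|+m$ and $\nu\lesssim|b|+m(|db|+m)$. Hence $\e\lesssim(\delta/m)^{1/2}+|db|^{1/3}+m^{1/4}$, and
\[
\int\frac{\e}{m}\,du\lesssim1+|db|^{1/3}\log(2+1/\delta)\lesssim1+|db|^2\delta^{-1/2}.
\]
For a real component $g$ of $b$ and a cutoff function $\zeta(y)$, integration by parts gives
\[
\int\zeta\,\frac{|dg|^2}{(|g|+\delta_0)^{1/2}}\,dy=-\int\Psi(g)\,\dv(\zeta\grad g)\,dy=O(1),\qquad \Psi(z)=\int_0^z\frac{dw}{(|w|+\delta_0)^{1/2}} .
\]
This is the required bound.
\end{proof}

\subsection{Rescaling near $\Sigma$}

\begin{proof}[Proof of Theorem \ref{adapted}]
Let $(H,P)$ be given by Lemma \ref{corank}. Norms and distances refer to $H$. Put
\[
r=\dist(\cdot,\Sigma)+P^{-1/2},\qquad \Omega=\{r<c_0\},\qquad \lambda=\lambda_{q+1},
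\]
so that $\Omega$ is empty if $\Sigma$ is. Choose $c_1$ small and $c_0$ much smaller. Since $\lambda$ vanishes on $\Sigma$, on the ball of radius $2c_1$ about a point of $\Omega$ we have $\sigma_2\gtrsim1$ and $|\lambda|\le\sigma_2/2$. There $\lambda$ and its eigenline $N$ are smooth and bounded.

Take a bounded orthonormal frame $X_1,\dots,X_{2n}$ with $X_{2k}=JX_{2k-1}$ and with $X_1,X_2$ spanning $N$. We call the other $X_i$ \emph{transverse}. By Theorem \ref{minimizer}, the flows of $X_1,X_2$ preserve $\Sigma$. In particular, if a function $g$ vanishes on $\Sigma$, so do $X_1g$ and $X_2g$.

\smallskip
\emph{Step 1: an auxiliary function.} Let $a(x)$ be the supremum of $|dg(x)|$ over all functions $g$ on the ball $B(x,c_1)$ of the chart which vanish on $\Sigma$ and satisfy $\|g\|_{\mathcal C^2}\le1$. Using a cutoff function, we see that shrinking this ball by a fixed factor changes $a$ by a bounded factor. Consequently
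\begin{equation}\label{alip}
a(y)\lesssim a(x)+\dist(x,y)
\end{equation}
for nearby points. For the same reason, the flows of $X_1,X_2$ for small times change $a$ only by a bounded factor. They also change $r$ only by a bounded factor. For a bounded function $g$ vanishing on $\Sigma$, the definition of $a$ and Taylor's formula give
\begin{equation}\label{ideal}
|dg|\lesssim a,\qquad |g|\lesssim r\,(|dg|+r).
\end{equation}

We claim that over the part of $\Omega$ in any ball of small fixed radius,
\begin{equation}\label{aint}
\int\Big(\Big(\frac ar\Big)^{2/3}+\frac{a}{Pr^3}\Big)\,dv_H\lesssim1 .
\end{equation}
Suppose that $a(x)>0$, and let $\mathcal B=B(x,ca(x))$ with $c$ small. By \eqref{alip}, $a\approx a(x)$ on $\mathcal B$. Choose $g$ as in the definition with $|dg(x)|\ge a(x)/2$. On $2\mathcal B$ we have $|dg|\lesssim a(x)$, and the derivative of $g$ in a fixed direction is $\gtrsim a(x)$. So the points within distance $\delta$ of $\Sigma$ fill a fraction $O(\delta/a(x))$ of $\mathcal B$. Summing over dyadic values $\delta\gtrsim P^{-1/2}$ of $r$, we find that the integral over $\mathcal B$ is $O(\mathrm{vol}\,\mathcal B)$. By Vitali's lemma, the set $\{a>0\}$ in our fixed ball is covered by such balls $\mathcal B$ of total volume $O(1)$. This proves \eqref{aint}.

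\smallskip
\emph{Step 2: the new cells.} On $\Omega$ put
\[
\tau=|d\lambda|+(a+r)^{2/3}r^{1/3},\qquad \ell=(r/\tau)^{1/2},\qquad
G^0=\ell^{-2}H|_N\oplus r^{-2}H|_{N^\perp},\qquad Q^0=Pr^2\ge1 .
\]
Note that
\begin{equation}\label{tau}
r\le\tau\lesssim a+r,\qquad \ell\le1,\qquad \ell\,(a+r)\le\tau .
\end{equation}
Outside $\Omega$ put $(G^0,Q^0)=(H,P)$ and keep the old cells, suitably shrunk. The two definitions are comparable where $r\approx1$.

For $x\in\Omega$, freeze $a,r,\tau,\ell$ at $x$. Set $W_i=\ell X_i$ for $i\le2$ and $W_i=rX_i$ for $i\ge3$. The new cell at $x$ is the map $\kappa$ of Lemma \ref{frames}, restricted to $|v|<c$. It is a bounded embedding, being the analogous map for the frame $(X_i)$ composed with a linear contraction. Each of its points is reached from $x$ by a displacement $O(cr)$ followed by flows of $X_2$ and $X_1$. So on the cell, $r$ and $a+r$ stay comparable to their values at $x$.

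If $Q^0(x)\ge4$, then $\dist(x,\Sigma)\ge r/2$, and the cell does not meet $\Sigma$. The shrunk cells centred outside $\Omega$ also avoid $\Sigma$ when $P$ is large. This gives (b).

\smallskip
\emph{Step 3: bounded geometry.} We claim that for each product $W$ of the fields $W_i$, possibly empty, we have on the cell
\begin{equation}\label{words}
|WX_j\lambda|\lesssim\tau,\qquad |W\lambda|\lesssim r\tau .
\end{equation}
Consider a product of the $X_i$ applied to $\lambda$. It is always $O(1)$. If it has no transverse factor, it is $O(r(a+r))$ by \eqref{ideal}. If it has one, it is $O(a+r)$. Indeed, commuting this factor to the left gives a sum of terms $Yg$, with $Y$ a bounded vector field and $g$ a bounded function vanishing on $\Sigma$.

With \eqref{tau}, these bounds give the first part of \eqref{words} for non-empty $W$. Hence $|d\lambda|$ varies by $O(c\tau)$ on the cell, so $\tau$ and $\ell$ also stay comparable to their values at $x$. In particular $|d\lambda|\lesssim\tau$ on the cell, and $|\lambda|\lesssim r\tau$ by \eqref{ideal}. The remaining cases of \eqref{words} follow from the same three bounds and \eqref{tau}.

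Evaluate $d\theta=-d\log P\wedge\theta$ on $(X_1,X_2,X_j)$ with $j\ge3$. Since $\theta(N,N^\perp)=0$, this gives
\[
\theta([X_1,X_2],X_j)=X_j\lambda+g_j\lambda ,
\]
with $g_j$ bounded. As $\theta|_{N^\perp}$ has a bounded inverse, the transverse components of $[X_1,X_2]$ are combinations of $\lambda$ and the $X_j\lambda$ with bounded coefficients. In the frame $(W_i)$ they are multiplied by $\ell^2/r=1/\tau$, so \eqref{words} controls them and all their derivatives. Every other structure function is multiplied by $\ell$, $r$ or $r^2/\ell$, each of which is $O(1)$. So Lemma \ref{frames} applies.

In the frame $(W_i)$, the tensors $J$ and $dv_H$ are constant, and $p\Theta/Q^0(x)$ has the block diagonal matrix
\begin{equation}\label{block}
\frac{P}{P(x)}\Big(\frac{\lambda}{r\tau}\oplus\theta|_{N^\perp}\Big),
\end{equation}
which is bounded by \eqref{words}. The frames of two overlapping cells differ by a bounded matrix, since they respect the same splitting and have comparable $r$ and $\ell$. The differential of the transition map is the product of this matrix with the matrices of Lemma \ref{frames}, so the transition map is bounded. Lemma \ref{smoothing} now provides a scale $(G,Q)\approx(G^0,Q^0)$. Property (a) follows from \eqref{block} and Lemma \ref{corank}.

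\smallskip
\emph{Step 4: proof of (c).} The complement of $\Omega$ contributes at most a multiple of the cost of $(H,P)$. On $\Omega$,
\[
Q^{n-1}dv_G\approx\frac{\tau}{r}\,P^{n-1}dv_H,\qquad\text{so}\qquad
Q^{n-2}dv_G\lesssim\Big(1+\frac{a}{Pr^3}\Big)P^{n-1}dv_H .
\]
By \eqref{aint}, the first integral in (c) is $O(p^{n-1})$. This also bounds the part of the second integral where $Q^0<4$. Where $|d\lambda|\le\tau/2$ we have $\tau/r\le2(1+a/r)^{2/3}$, and \eqref{aint} applies again.

There remain the points $x\in\Omega$ with $Q^0\ge4$ and $|d\lambda|>\tau/2$. For $i\le2$ we have $|X_i\lambda|\lesssim r(a+r)\le\tau\sqrt{r\tau}$, which is small compared with $\tau$ because $c_0$ is small. So $|W_i\lambda(x)|\gtrsim r\tau$ for some $i\ge3$. The cell avoids $\Sigma$, so $\lambda$ does not change sign on it, and $|W_i^2\lambda|\lesssim r\tau$ there. Taylor's formula along the flow of $W_i$ then forces $|\lambda(x)|\gtrsim r\tau$. By \eqref{block}, $\sigma_1(x)\gtrsim1$ for the new scale. These points therefore do not occur in the second integral if $c_*$ is small.
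\end{proof}

\section{Asymptotics of the traces}\label{S5}

We now use the scale $(G,Q)$ of Theorem \ref{adapted}, and $\nabla$ is again the Clifford connection. Decreasing $c_*$ preserves (b) and (c). By (a), we may thus assume that $\sigma_2\ge4c_*$ on each cell with $Q\ge1/c_*$ at the centre.

Choose $\eta$ much smaller than the radius of the cells and the convexity radius of $G$ in the charts, and such that $\sigma_1$ varies by less than $c_*/4$ on any ball of radius $4\eta$. Fix $f$ as in Theorem \ref{traces}. By (c), for each fixed $C$,
\begin{equation}\label{small}
\mathrm{vol}_G\{Q\le C\}=O(p^{n-1}).
\end{equation}

\subsection{Local estimates}

\begin{lemma}\label{local}
Suppose that $Q(x)\ge1/c_*$, and that on the cell centred at $x$ either $\lambda_j\ge0$ everywhere or $\lambda_{j+1}\le0$ everywhere. Then
\[
\Tr_j\big[\mathbf 1_{B(x,\eta)}f(D)\big]\lesssim
\begin{cases}1&\text{if }\sigma_1(x)\ge c_*/2,\\ Q(x)^{n-1}&\text{otherwise.}\end{cases}
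\]
\end{lemma}

\begin{proof}
Since $f\ge0$, the trace on invariant forms is at most the trace on all forms. We may therefore work in the chart, at the price of a factor $|\Gamma|$.

On $B(x,4\eta)$ there is a bounded splitting $T^{1,0}M=V_-\oplus N\oplus V_+$ into sums of eigenspaces, with $\theta$ negative on $V_-$ and positive on $V_+$. In the first case $N=0$. In the second, $N$ is the eigenline of the eigenvalue $\lambda_N$ of smallest absolute value. Take a bounded unitary frame $(w_i)$ adapted to the splitting. Let $\e_i=-1,0,1$ according as $w_i$ lies in $V_-$, $N$ or $V_+$, and let $I_\pm=\{i:\e_i=\pm1\}$. For a $(0,j)$-form $\phi$ supported in $B(x,3\eta)$, put
\[
\mathcal N(\phi)=\sum_i(1-\e_i)\|\nabla_{w_i}\phi\|^2+(1+\e_i)\|\nabla_{\bar w_i}\phi\|^2 .
\]

Integration by parts gives
\[
\|\nabla_{w_i}\phi\|^2-\|\nabla_{\bar w_i}\phi\|^2=\langle pR^L(w_i,\bar w_i)\phi,\phi\rangle+\langle\nabla_{Y_i}\phi,\phi\rangle+O(\|\phi\|^2),
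\]
with $Y_i$ a bounded complex vector field. For each $k$, the form $\mathcal N$ controls one of $\nabla_{w_k}\phi$ and $\nabla_{\bar w_k}\phi$. These two operators are adjoint, up to sign and a bounded term. So $|\langle\nabla_{Y_i}\phi,\phi\rangle|\lesssim\mathcal N(\phi)^{1/2}\|\phi\|+\|\phi\|^2$. Multiplying by $\e_i$, summing, and using \eqref{lich}, we obtain
\begin{equation}\label{basic}
\tfrac12\mathcal N(\phi)+2\pi\langle Q\,\mathcal V\phi,\phi\rangle\le C\big(\|D\phi\|^2+\|\phi\|^2\big).
\end{equation}
Diagonalize $\theta$ at a point, with the eigenvalues in increasing order. Then $\mathcal V$ acts on $\bar w^I$ by
\[
2\sum_{i\in I\cap I_+}\lambda_i+2\sum_{i\in I_-\setminus I}|\lambda_i|\pm\lambda_N .
\]
The sign is $+$ exactly when $I$ contains the index of $N$, and the last term is absent if $N=0$.

If $N=0$, the hypothesis excludes $|I_-|=j$, so $\mathcal V\gtrsim1$ in degree $j$. If $N\ne0$, then $\mathcal V\ge0$ in degree $j$. This is clear when one of the two sums is non-empty. If $I=I_-$, the hypothesis gives $\lambda_N=\lambda_{j+1}\le0$. If $I$ is $I_-$ together with the index of $N$, it gives $\lambda_N=\lambda_j\ge0$.

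By \eqref{lich} we also have $\|\nabla\phi\|^2\lesssim\|D\phi\|^2+Q(x)\|\phi\|^2$. Take a bounded real orthonormal frame $(X_i)$, with $X_1,X_2$ spanning the real plane underlying $N$ if $N\ne0$. Let $\mathcal F_\mu$ be the span of the Dirichlet eigenforms of $D^2$ on $B(x,3\eta)$, in degree $j$, with eigenvalue at most $\mu$. We have shown that on $\mathcal F_\mu$
\[
\|\nabla_{X_i}\phi\|\lesssim A_i\|\phi\|,\qquad
A_i=\begin{cases}(1+\mu)^{1/2}&\text{if }N=0\text{ or }i\le2,\\ (1+\mu)^{1/2}Q(x)^{1/2}&\text{otherwise.}\end{cases}
\]

Let $\Pi_i\phi(y)$ be the average, over $|v|\le c/A_i$, of $\phi(e^{vX_i}y)$ transported back to $y$ along the trajectory. Then $\|\Pi_i\|\lesssim1$ and $\|\Pi_i\phi-\phi\|\lesssim cA_i^{-1}\|\nabla_{X_i}\phi\|$. Put $\Pi=\Pi_1\cdots\Pi_{2n}$. Since $\Pi-1=\sum_i\Pi_1\cdots\Pi_{i-1}(\Pi_i-1)$, we have $\|\Pi\phi\|\ge\|\phi\|/2$ on $\mathcal F_\mu$ if $c$ is small.

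The map $v\mapsto e^{v_{2n}X_{2n}}\circ\dots\circ e^{v_1X_1}(y)$ is an embedding with Jacobian $\approx1$. So the kernel of $\Pi$ is $O(\prod A_i)$, and for each $y$ it is supported in a set of volume $O(\prod A_i^{-1})$. Using the Hilbert--Schmidt norm, we get
\[
\dim\mathcal F_\mu\le4\|\Pi\|^2_{HS}\lesssim\prod_iA_i .
\]
This is $(1+\mu)^n$ in the first case and $(1+\mu)^nQ(x)^{n-1}$ in the second. By finite propagation speed, the trace in the statement can be computed with the Dirichlet operator. It is thus at most the sum of $f(\sqrt\mu)$ over the Dirichlet eigenvalues $\mu$. The lemma follows since $f$ decays rapidly.
\end{proof}

\subsection{A localized index formula}

\begin{lemma}\label{index}
Let $\chi\colon M\to[0,1]$ be a bounded smooth function with $Q=O(1)$ on $\supp d\chi$. Then
\[
\Str[\chi f(D)]=\rk(E)\frac{p^n}{n!}\int_M\chi\,\Theta^n+O(p^{n-1}).
\]
\end{lemma}

\begin{proof}
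\emph{Step 1: from $D$ to $D^c$.} Take a bounded function $\zeta$, equal to $1$ within distance $2\eta$ of $\supp d\chi$ and supported where $Q=O(1)$. Put $D_0=D+\zeta(D^c-D)$. On the diagonal, the kernels of $f(D)$ and $f(D_0)$ agree at distance more than $\eta$ from $\supp\zeta$, and they are $O(1)$ elsewhere. By \eqref{small}, $\Str[\chi f(D)]-\Str[\chi f(D_0)]=O(p^{n-1})$.

Let $\Phi=D^c-D_0$ and $D_s=D_0+s\Phi$. The function $\chi$ is locally constant within distance $\eta$ of $\supp\Phi$. Hence $\chi e^{ivD_s}\Phi=e^{ivD_s}\chi\Phi$ for $|v|\le\eta$. Duhamel's formula gives
\[
\frac{d}{ds}\Str[\chi f(D_s)]=\frac{d}{dt}\Big|_{t=0}\Str\big[f(D_s+t\chi\Phi)\big]=0 ,
\]
because the last supertrace is an index. So we may replace $D$ by $D^c$.

\smallskip
\emph{Step 2: from $f$ to the small time heat kernel.} Let $\varphi\ge0$ be an even cutoff function supported in $[-\eta,\eta]$ and equal to $1$ near $0$. For $0<u\le1$, let $f_u$ be the function with $f_u(0)=1$ whose Fourier transform is proportional to $\varphi(\xi)e^{-\xi^2/4u}$. Then $f_u(z)-e^{-uz^2}\to0$ in the Schwartz space as $u\to0$. The function $k_u(z)=(f(z)-f_u(z))/z$ is odd, and $\supp\hat k_u\subset[-\eta,\eta]$. Moreover
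\begin{equation}\label{ku}
k_u(z)+\int_u^1ze^{-vz^2}\,dv
\end{equation}
stays in a bounded subset of the Schwartz space. Since the supertrace vanishes on supercommutators,
\begin{equation}\label{transg}
\Str\big[\chi\,(f-f_u)(D^c)\big]=-\tfrac12\Str\big[[D^c,\chi]\,k_u(D^c)\big].
\end{equation}

By \eqref{kernel}, \eqref{small} and a partition of unity, the right side is a sum of $O(p^{n-1})$ integrals. Each is attached to an element $\gamma\in\Gamma$ and to a ball of radius $\eta$ on which $Q=O(1)$. In each one we may replace $D^c$ by an extension $\mathcal D$, a Dirac-type operator with bounded coefficients on a fixed torus. The function \eqref{ku} then contributes $O(1)$, uniformly in $u$. What is left is the integral over $v\in[u,1]$ of the kernel $\gamma(\mathcal De^{-v\mathcal D^2})(\gamma^{-1}x,x)$, integrated in $x$ against a bounded section.

An element $\gamma$ contributes only if it moves some point of the ball by at most $\eta$. It then fixes the centre of mass of the orbit of this point under the powers of $\gamma$. In normal coordinates about this centre, $\gamma$ is an orthogonal map of order at most $|\Gamma|$, so $|\gamma x-x|$ is comparable to the distance from $x$ to the fixed subspace. The small time expansion of the heat kernel and Laplace's method \cite[Chapters 2 and 6]{BGV} show that the integral in $x$ is a polynomial in $v^{-1/2}$, plus a remainder $O(1)$. The bound on the remainder is uniform, since it depends on finitely many derivatives of the data.

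Thus \eqref{transg} is a linear combination of $\log u$ and of finitely many powers $u^{-j/2}$, $j\ge1$, plus a term which is $O(p^{n-1})$ uniformly in $u$. For fixed $p$, the left side of \eqref{transg} has a limit as $u\to0$, by \eqref{lit}. So the linear combination is zero, and $\Str[\chi f(D^c)]$ differs from \eqref{lit} by $O(p^{n-1})$.

\smallskip
\emph{Step 3: the characteristic forms.} The strata $Z$ have volume $O(1)$ in each ball of radius $\eta$, being linear in the normal coordinates just used. So the terms of \eqref{lit} of degree at most $n-2$ in $p\Theta$ are $O(\int_MQ^{n-2}dv_G)=O(p^{n-1})$. On a stratum $Z$, the only other term is $\chi\,(p\Theta)^{n-1}$ times a coefficient $O(1)$. Its integral is $O(p^{n-1})$, as one sees using the fixed metric $\omega$.

On $M$, the term of degree $n$ is the main term. The term of degree $n-1$ is a multiple of
\[
\int_M\chi\,(p\Theta)^{n-1}\wedge\Big(c_1(E,h^E)+\tfrac12\rk(E)\,c_1(\det TM,G)\Big).
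\]
With $\omega$ in place of $G$, this would be $O(p^{n-1})$. By Definition \ref{scale}, $c_1(\det TM,G)-c_1(\det TM,\omega)=d\alpha$ for a bounded $1$-form $\alpha$. By Stokes' formula, the difference is a multiple of $\int_Md\chi\wedge\alpha\wedge(p\Theta)^{n-1}$, which is $O(p^{n-1})$ by \eqref{small}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{traces}]
Cover $M$ by balls $B(x_i,\eta)$ with bounded overlap, and take a bounded subordinate partition of unity $(\zeta_i)$. Put $\chi=\sum\rho_i\zeta_i$, where $\rho_i$ is the mean of $\rho$ on $B(x_i,\eta)$. By (b), there is a constant $C$ such that on $\{Q>C\}$ the function $\chi$ is locally constant, takes the values $0$ and $1$, and equals $\rho$ almost everywhere. Since $\Theta^n=0$ on $\{\lambda_{q+1}=0\}$, \eqref{small} gives
\[
\int_M\chi\,(p\Theta)^n=\int_M\rho\,(p\Theta)^n+O(p^{n-1})=(-1)^qp^nI_q(h^L)+O(p^{n-1}).
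\]
Now write
\begin{multline*}
\sum_{j\le q}(-1)^{q-j}\Tr_j[f(D)]=(-1)^q\Str[\chi f(D)]\\
+\sum_{j\le q}(-1)^{q-j}\Tr_j[(1-\chi)f(D)]-\sum_{j>q}(-1)^{q-j}\Tr_j[\chi f(D)].
\end{multline*}
By Lemma \ref{index}, the first term is $\rk(E)p^nI_q(h^L)/n!+O(p^{n-1})$.

We estimate the other terms ball by ball. Those with $Q(x_i)$ below a large constant contribute $O(p^{n-1})$ in total, by \eqref{kernel} and \eqref{small}. On any other ball, either $\chi=1$ or $\chi=0$. If $\chi=1$, only the degrees $j>q$ contribute, and $\lambda_j\ge\lambda_{q+1}\ge0$ on the cell. If $\chi=0$, only the degrees $j\le q$ contribute, and $\lambda_{j+1}\le\lambda_{q+1}\le0$ on the cell. In both cases Lemma \ref{local} applies. The total contribution is therefore at most a multiple of
\[
\mathrm{vol}_G(M)+\int_{\{\sigma_1<c_*\}}Q^{n-1}dv_G ,
\]
which is $O(p^{n-1})$ by (c).
\end{proof}

\section{Proof of the inequalities}\label{S6}

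\begin{proof}[Proof of Theorem \ref{main}]
For $q=n$, the assertion follows from Kawasaki's Riemann--Roch theorem \cite{Ka}, that is, from \eqref{lit} with $\chi=1$ and $G=\omega$. Let $q<n$.

We may assume that $n\ge3$. Indeed, take the product of $M$ with an elliptic curve carrying a positively curved line bundle of degree one. This raises $n$ by one, and by the K\"unneth formula it multiplies both the left side of \eqref{new} and its main term by $p$.

Suppose that $I_q(h')<I_q(h^L)$ for some smooth metric $h'$ on $L$. The orbifold inequality \eqref{old} of \cite{Pu}, applied to $h'$, gives \eqref{new} with $C=0$ for all large $p$. Increasing $C$ takes care of the remaining $p$.

Otherwise $h^L$ minimizes $I_q$, and Theorems \ref{minimizer}, \ref{adapted} and \ref{traces} apply. Take $f=g^2$, where $g$ is a real even Schwartz function with $g(0)=1$ and $\supp\hat g\subset[-\eta/2,\eta/2]$. We finish as in \cite{Bi} and \cite[Section 4]{Pu}. Let $F_j^\mu$ be the eigenspace of $D^2$ in degree $j$ for the eigenvalue $\mu$. By Hodge theory, $F_j^0\simeq H^j(M,L^p\otimes E)$. For $\mu>0$ the complex $(F^\mu_\bullet,\db)$ is exact, so
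\[
\sum_{j\le q}(-1)^{q-j}\dim F_j^\mu=\dim\db F_q^\mu\ge0 .
\]
Multiplying by $f(\sqrt\mu)\ge0$ and summing over $\mu$, we get
\[
\sum_{j\le q}(-1)^{q-j}\dim H^j(M,L^p\otimes E)\le\sum_{j\le q}(-1)^{q-j}\Tr_j[f(D)].
\]
Theorem \ref{traces} now gives \eqref{new}. Adding \eqref{new} for $q$ and $q-1$ gives \eqref{weak}.
\end{proof}

\section{Degenerate curvature and Moishezon orbifolds}\label{S7}

\begin{proof}[Proof of Theorem \ref{appl}]
Part (i) is immediate from \eqref{weak}. For (ii), let $s_q$ be the left side of \eqref{new}. The inequality \eqref{new} is trivial for $q<0$. For $q=n+1$ it follows, after increasing $C$, from the two-sided estimate for $q=n$. Writing $h^j=\dim H^j(M,L^p\otimes E)$, we have
\[
h^q\ge h^q-h^{q-1}-h^{q+1}=-(s_{q+1}+s_{q-2}).
\]
It remains to apply \eqref{new} for $q+1$ and $q-2$.
\end{proof}

\begin{remark}
If $M(q-1)=M(q+1)=\emptyset$, then \eqref{weak} and Theorem \ref{appl}(ii) determine $\dim H^q(M,L^p\otimes E)$ up to $O(p^{n-1})$. For $q=0$, Theorem \ref{appl}(ii) reads
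\[
\dim H^0(M,L^p\otimes E)\ge\rk(E)\frac{p^n}{n!}\int_{M(\le1)}\Theta^n-O(p^{n-1}).
\]
This sharpens the estimate from which \cite[Theorem 5]{Pu} deduces that a connected $M$ with $\int_{M(\le1)}\Theta^n>0$ is a Moishezon orbifold.
\end{remark}

\end{document}
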